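\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{step}[thm]{}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{parg}[thm]{}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ol}{\mathcal{O}}
\newcommand{\N}{\mathcal{N}_1}
\newcommand{\Nu}{\mathcal{N}^1}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\Mov}{\operatorname{Mov}}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Pic}{\operatorname{Pic}}
\title{Factorial terminal Fano $4$-folds with large Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{tocdepth}{1}
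{\footnotesize\tableofcontents}

\section{Introduction}
\noindent Up to dimension $3$, the largest Picard number of a smooth complex Fano variety can be read off the classification. In dimension $4$ it has been found through birational geometry. Casagrande \cite[Th.~1.1]{C20} proved that $\rho_X\leq 18$, with equality only for products of surfaces, if the smooth Fano $4$-fold $X$ has a non-constant rational contraction of fiber type with target other than $\pr^1$ and $\pr^2$. The assumption on the fibration was removed in \cite{C22,C24}, where $X$ is shown to be a product when $\rho_X\geq 13$. This threshold was lowered to $12$ by Casagrande and Secci \cite{CS}, and then to the optimal value $10$ by Casagrande \cite{C25}.

All these results concern smooth varieties. For singular Fano $4$-folds, the closest result we know is Della Noce's theorem on the Lefschetz defect \cite{DN}, which bounds $\rho_X$ in terms of the Picard numbers of divisors in $X$. We prove that the optimal statement holds with singularities, and with no fibration.

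\begin{thm}\label{main}
Let $X$ be a Fano $4$-fold with locally factorial, terminal singularities. If $\rho_X\geq 10$, then $X$ is a product of two smooth del Pezzo surfaces.
\end{thm}
\begin{corollary}
Every Fano $4$-fold $X$ with locally factorial, terminal singularities has $\rho_X\leq 18$, with equality only for products of del Pezzo surfaces of degree $1$. If $X$ is singular, then $\rho_X\leq 9$.
\end{corollary}

The singularities need not be isolated, nor local complete intersections. The proof does not use the smooth case, so it also gives a new proof of \cite[Th.~1.1]{C25}. The threshold is sharp, as there are smooth examples with $\rho_X=9$ which are not products \cite{CCF,Se}. Moreover ``locally factorial'' cannot be weakened to ``$\Q$-factorial and Gorenstein''.

\begin{example}
Let $S\subset\pr(1,1,1,2)$ be a general surface $w^2=f_4(x,y)+z^2f_2(x,y)+z^4$. It is a del Pezzo surface of degree $2$, and $\iota\colon(z,w)\mapsto(-z,-w)$ has exactly four fixed points. By the Lefschetz formula, $\Pic(S)^\iota$ has rank $5$. So $X=(S\times S)/(\iota,\iota)$ is a Fano $4$-fold with $\rho_X=10$, whose singularities are $16$ points of type $\frac12(1,1,1,1)$. It is $\Q$-factorial, Gorenstein and terminal. Having isolated singular points, it is not a product. We do not determine the threshold for this larger class.
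\end{example}

Let us describe the strategy. In \S\S\ref{contractions}--\ref{prel} we extend to our setting the description of flips and of fixed prime divisors given in the smooth case in \cite{C13,C17}. In \S\ref{3folds} we treat rational contractions onto $3$-folds; the first steps follow \cite{C13,C20,CS}. In \S\ref{no3folds} we treat the remaining case, by showing that either the movable cone of $X$, or one of its facets, is the cone over a right-angled polytope. For a facet, this structure comes from the intersection form on the center of a divisorial contraction. We then study the vertices at infinity of the polytope.

The use of polytopes to bound Picard numbers is due to Nikulin \cite{Ni94}, and our count of faces is modelled on Potyagailo and Vinberg \cite{PV}. The idea of studying the surfaces which are centers of divisorial contractions comes from \cite{C24}, and that of using generic fibers from \cite{C25}.

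\subsection{Notation and terminology}
We work over $\mathbb{C}$, and follow \cite{C20,HK,KM} for rational contractions, small $\Q$-factorial modifications (SQM's), fixed prime divisors and the usual cones. \emph{Factorial} means locally factorial. The \emph{degree} of a curve is its anticanonical degree, and a \emph{line} is an irreducible curve of degree $1$. A class in $\N(W)$ is \emph{integral} if it is integer valued on $\Pic(W)$. The span of the classes of curves in $Z\subset W$ is $\N(Z,W)$. We use one letter for a divisor and its transforms, and identify $\Nu$ of the target of a rational contraction with its pull-back.

The varieties that we contract are of Fano type, hence Mori dream spaces when $\Q$-factorial \cite{BCHM}. In particular, a Cartier divisor which is trivial on the curves contracted by a contraction descends to a Cartier divisor. We use the following facts.
\begin{enumerate}[(F1)]
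\item A contraction of fiber type $f\colon W\to T$ is \emph{special} if $T$ is $\Q$-factorial and no prime divisor has image of codimension $\geq2$. It is \emph{quasi-elementary} if moreover preimages of prime divisors are irreducible; this holds if $f$ is elementary. Every rational contraction of fiber type is a special one followed by a birational morphism. If $f$ is special and $K$-negative, and $W$ is factorial and canonical, then so is $T$ \cite[Prop.~2.2, Prop.~2.13, Lemma 2.21]{C20}.
\item Let $f$ be special with general fiber $F$, and let $B_i\subset T$ be the prime divisors whose preimage has $r_i\geq2$ components. Then $\rho_W=\rho_T+\dim\N(F,W)+\sum(r_i-1)$. These components are fixed, and any choice of $r_i-1$ of them for each $i$ can be contracted over $T$, after flips \cite[Th.~2.15, Cor.~2.16, Lemma 2.19]{C20}. The pull-back of any prime divisor has a reduced component \cite{GHS}.
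\item Let $V$ be a Gorenstein canonical Fano variety with $-K_V\equiv\alpha A$, where $A$ is an ample Cartier divisor. The numerator of $\alpha$ is at most $\dim V+1$, with equality only if $V$ is a projective space \cite[\S5]{Fu}.
\end{enumerate}

\section{Contractions of factorial terminal $4$-folds}\label{contractions}
\noindent This section collects the properties of $K$-negative contractions that we need.

\subsection{Birational contractions}
Here $W$ is a projective, factorial, terminal $4$-fold, and $L=-K_W$.

\begin{lemma}\label{surfaces}
Let $h\colon W\to T$ be a $K$-negative contraction with $\dim T\geq3$ and fibers of dimension $\leq2$. Let $\Xi$ be an irreducible surface in a fiber, and $\tilde\Xi$ its minimal resolution. Then $(\tilde\Xi,L)$ is $(\pr^2,\ol(1))$, or a $\pr^1$-bundle with fibers of degree $1$, or $(\pr^2,\ol(2))$. In the last case we call $\Xi$ a \emph{Veronese}; otherwise $\Xi$ is covered by lines.
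\end{lemma}
\begin{proof}
By torsion freeness \cite{Ko86} we have $R^2h_*\omega_W=0$. Hence $H^2(\Xi,-L)=0$, so $H^2(\tilde\Xi,-L)=0$ and $H^0(K_{\tilde\Xi}+L)=0$. A nef adjoint divisor $K_{\tilde\Xi}+L$, with $L$ nef and big, has a section \cite[Th.~3.1]{Ka00}. So $K_{\tilde\Xi}+L$ is negative on an extremal ray. This ray is not spanned by a $(-1)$-curve, by minimality, and the list follows.
\end{proof}

The dimensions of the loci and the Gorenstein property in the next lemma are due to Takagi \cite[Cor.~2.3]{Ta}. We include a proof.

\begin{lemma}\label{flip}
Let $h\colon W\to T$ be a $K$-negative small elementary contraction, with flip $h^+\colon W^+\to T$.
\begin{enumerate}[$(a)$]
\item $W^+$ is factorial and terminal, $\Exc(h^+)$ is a finite union of curves, and $W^+$ is smooth at their general points.
\item Each component of $\Exc(h)$ is a surface contracted to a point, covered by a family of lines any two of which meet. We call it a \emph{plane}.
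\end{enumerate}
\end{lemma}
\begin{proof}
Every divisor centered in $\Exc(h^+)$ has discrepancy $>1$ \cite[Lemma 3.38]{KM}. As $W^+$ is terminal, hence smooth in codimension $2$, $\Exc(h^+)$ contains no surface. A singular terminal $3$-fold point carries a divisor of discrepancy $\leq1$ \cite{Ka93,Ma}, so $W^+$ is generically smooth along the flipped curves. In particular $h(\Exc(h))$ is finite. The exceptional divisors of the normalized graph of the flip map onto $\Exc(h)$, and are finite over $\Exc(h)\times\Exc(h^+)$. So $\Exc(h)$ is a union of surfaces $\Xi$.

Outside a finite set, $W$ has hypersurface singularities. A rational curve of degree $d$ which avoids this set and meets the smooth locus moves in a family of dimension $\geq d+1$ \cite[II.1.3]{Ko96}. So $\Xi$ is not a Veronese. If $\tilde\Xi$ is ruled, then either all rulings pass through one point of $\Xi$, or they deform in a $2$-dimensional family in $\Xi$. This gives $(b)$.

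Shrink $T$ around a point. Then $|L|$ is free by \cite[Th.~5.1]{AW}, which applies to $K$-negative birational contractions with fibers of dimension $\leq2$, and to those of fiber type with fibers of dimension $1$. A general $H\in|L|$ is terminal and $(W,H)$ is plt. The pair $(W^+,H^+)$ is crepant to $(W,H)$, and $H\dasharrow H^+$ is crepant and an isomorphism in codimension $1$. So $(W^+,H^+)$ is plt, and $H^+$ is a Gorenstein terminal $3$-fold containing $\Exc(h^+)$. Its singularities are isolated hypersurface singularities, so their links are simply connected. Now $K_{W^+}$ is Cartier outside a finite set. In the index one cover at a point of this set, the preimage of $H^+$ is a normal germ, \'etale over $H^+$ off that point. Thus the index is $1$.

Finally let $C$ be a line contracted by $h$. For any divisor $D$, the divisor $D+(D\cdot C)K_W$ descends to a Cartier divisor on $T$. So $D$ is Cartier on $W^+$.
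\end{proof}

\begin{remark}\label{oneside}
The argument with the graph shows that for any flip of $\Q$-factorial $4$-folds, $K$-negative or not, one of the two exceptional loci contains a surface.
\end{remark}

\begin{lemma}\label{divisorial}
Let $\sigma\colon W\to W_0$ be a $K$-negative elementary contraction of a divisor $D$, of discrepancy $a$. Let $\Phi$ be a general fiber of $D\to\sigma(D)$.
\begin{enumerate}[$(a)$]
\item If $\sigma(D)$ is a surface, then $a=1$ and $\Phi$ is a line with $D\cdot\Phi=-1$.
\item If $a>1$, then either $a=2$ and $\Phi$ is $\pr^2$ or a $3$-dimensional quadric, or $a=3$ and $\Phi=\pr^3$. In all cases $-D_{|\Phi}=\ol(1)$. For $\Phi=\pr^2,\pr^3$, $\sigma$ is a smooth blow-up over the general point of $\sigma(D)$.
\item If $a\leq 1$, then $D$ is covered by contracted lines, except possibly when $a=1$ and $\sigma(D)$ is a point.
\end{enumerate}
\end{lemma}
\begin{proof}
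Part $(a)$ holds because $W$ and $W_0$ are smooth in codimension $2$. Note that a limit of contracted lines is a line. Let $d=\dim\Phi\geq2$. After cutting $W_0$ by a general hyperplane if $d=2$, $\Phi$ is a reduced connected Cartier divisor contracted to a point. Set $A=-D_{|\Phi}$, so that $L_{|\Phi}\equiv aA$, and $P(t)=\chi(\Phi,tA)$. If $M$ is a Cartier divisor with $M_{|\Phi}\equiv tA$ and $t\geq-a$, relative vanishing for $M$ and $M-\Phi$ gives $H^i(\Phi,M)=0$ for $i>0$. Thus $P(0)=1$, $P(-a)=0$, $h^0(A)=P(1)$ and $h^0(L_{|\Phi})=P(a)$. By duality $P(t)=(-1)^dP(-a-1-t)$.

If $d=2$, then $P(t)=(t+1)(t+a)/a$, so $A^2=2/a$ and $L_{|\Phi}^2=2a$. For $a>1$ we get $a=2$, $A^2=1$ and $h^0(A)=3$. So $\Phi=\pr^2$, by the classification of polarized varieties of $\Delta$-genus $0$ \cite[\S5]{Fu}. For $a\leq1$ no component of $\Phi$ is a Veronese, and Lemma \ref{surfaces} applies.

If $d=3$ and $a\neq1$, then $P(t)=(t+1)(t+a)(2t+a+1)/(a^2+a)$. Set $n=A^2\cdot L=12/(a+1)$. Both $A^3=n^2/(12-n)$ and $L_{|\Phi}^3=(12-n)^2/n$ are integers, so $a\in\{3,2,\frac12,\frac13\}$. Then $(\Phi,A)$ in the first two cases, and $(\Phi,L)$ in the last two, has $\Delta$-genus $0$ and degree $1,2,2,1$ respectively.
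\end{proof}

\subsection{Targets of contractions of fiber type}
\begin{lemma}\label{base}
Let $h\colon W\to T$ be a $K$-negative contraction of relative dimension $1$ between Gorenstein canonical varieties, and suppose that $\dim h^{-1}(t)=1$. Then the components of $h^{-1}(t)$ have total degree $\leq2$. If $h^{-1}(t)$ meets the smooth locus of $W$, then $T$ is smooth at $t$.
\end{lemma}
\begin{proof}
Near the fiber $|-K_W|$ is free \cite{AW}, and a general member $H$ is finite of degree $2$ over $T$. By \cite[Prop.~7.6]{Ko86} we have $h_*\ol_H/\ol_T\cong R^1h_*\omega_W\cong\omega_T$. So $H\to T$ is flat. Under the last assumption $H$ has a smooth point over $t$, hence $T$ is smooth at $t$.
\end{proof}

\begin{lemma}\label{dP}
Let $W$ be factorial, canonical and of Fano type, and $h\colon W\to\Sigma$ a $K$-negative special contraction onto a surface with $\rho_\Sigma\geq3$. Suppose that for every irreducible curve $B$ with $B^2<0$ there is an integral class $C$ with $h_*C\in\R[B]$ and $h^*B\cdot C=-1$. Then $\Sigma$ is a smooth del Pezzo surface.
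\end{lemma}
\begin{proof}
By (F1), $\Sigma$ is a factorial, canonical, rational surface. The Picard lattice of its minimal resolution is thus the orthogonal sum of $\Pic(\Sigma)$ and the exceptional lattice, so both are unimodular. Hence $h_*C\in\Pic(\Sigma)$, and $B\cdot h_*C=-1$ forces $B^2=-1$. As $B$ is contracted to a rational singularity, $p_a(B)=0$ and $-K_\Sigma\cdot B=1$. These curves generate the cone of curves, so $-K_\Sigma$ is ample. The exceptional lattice is then even, definite and unimodular of rank $\leq6$, so it is zero.
\end{proof}

\section{Preliminary results on Fano $4$-folds}\label{prel}
\noindent From now on $X$ is a factorial terminal Fano $4$-fold. We describe its SQM's, settle the case of large Lefschetz defect, and then study fixed prime divisors.

\subsection{Rational contractions}
Given a birational rational contraction $X\dasharrow W$, let $Z_W\subset W$ be the locus where the inverse map is not a local isomorphism.

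\begin{lemma}\label{cost}
Suppose that $W$ is factorial. Then $W$ is terminal. An irreducible curve not contained in $Z_W$, and meeting it in $s$ points, has degree $\geq1+s$. Hence a line or a plane which meets $Z_W$ is contained in $Z_W$.
\end{lemma}
\begin{proof}
On a common resolution write $-K_W=-K_X+G$, omitting pull-backs. By the negativity lemma, $G$ is an effective Cartier divisor, supported on the full preimage of a closed subset of $W$. Outside this subset $W\dasharrow X$ is a morphism, as $-K_X$ is ample. It contracts no divisor, so it is an open immersion. Thus the subset is $Z_W$, and the statements follow.
\end{proof}

\begin{lemma}\label{SQM}
Let $X\dasharrow X'$ be a SQM.
\begin{enumerate}[$(a)$]
\item $X'$ is factorial and terminal, and is obtained by $K$-negative flips with pairwise disjoint loci. Thus $X\dasharrow X'$ is an isomorphism outside a union of planes, and $Z_{X'}$ is a finite union of curves, called \emph{exceptional curves}. All other curves have positive degree, and no line meets $Z_{X'}$.
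\item An exceptional curve $\ell$ has class $-(K_{X'}\cdot\ell)\lambda$, where $K_{X'}\cdot\ell>0$ and $\lambda$ is the class of a line in a corresponding plane $\Pi\subset X$. Moreover $\N(\Pi,X)=\R\lambda$. We call $\lambda$ a \emph{flipping class}.
\item For a prime divisor $D$, the space $\N(D,X)$ is contained in the span of $\N(D,X')$ and of one flipping class for each connected component of $Z_{X'}$ meeting $D$.
\item Every rational contraction of $X$ is a $K$-negative morphism on some SQM.
\end{enumerate}
\end{lemma}
\begin{proof}
A MMP for a movable divisor, with scaling of $-K_X$, consists of $K$-negative flips. By induction and Lemmas \ref{flip} and \ref{cost}, each flipping locus avoids the earlier flipped curves. This gives $(a)$, $(b)$ and $(c)$. At the end $-K$ is relatively nef, hence relatively ample, as no curve has degree $0$.
\end{proof}

\begin{remark}\label{generic}
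Let $X\dasharrow T$ be a non-constant rational contraction. Every small elementary contraction of a SQM of $X$ sends its exceptional locus to a finite set. So all SQM's which map to $T$ agree outside finitely many fibers. In the fiber type case they have the same generic fiber $V$, a Fano variety over $\mathbb{C}(T)$. A movable divisor on $V$ extends to a divisor which is nef over $T$ on one of them. Hence $V$ has no small contraction, and every contraction of $V$ is induced by a rational contraction of $X$ over $T$.
\end{remark}

\subsection{The Lefschetz defect}
Let $\delta_X$ be the maximal codimension of $\N(D,X)$ in $\N(X)$, for $D$ a prime divisor.

\begin{proposition}\label{product}
If $\delta_X\geq4$, then $X$ is a product of smooth del Pezzo surfaces.
\end{proposition}
\begin{proof}
By the main theorem of \cite{DN} there is a finite morphism $(\xi,\eta)\colon X\to\Sigma_1\times\Sigma_2$ onto a product of normal surfaces, with $\rho_{\Sigma_1}\geq5$ and $\rho_X=\rho_{\Sigma_1}+\rho_{\Sigma_2}$. After Stein factorization $\xi$ and $\eta$ are contractions. The curves in any fiber of $\xi$ span $\ker\xi_*$, so $\xi$ is quasi-elementary \cite[Prop.~2.2]{C20}.

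Let $\Sigma_1\to\Sigma_1'$ contract a negative curve $B$. The Stein factorization of $X\to\Sigma_1'\times\Sigma_2$ is an elementary contraction of the prime divisor $\xi^*B$ onto a surface. So there is a line $C$ with $\eta_*C=0$, $\xi(C)=B$ and $\xi^*B\cdot C=-1$. By Lemma \ref{dP}, $\Sigma_1$ is a smooth del Pezzo surface, and $\xi_*C=B$. These lines span $\ker\eta_*$, and $K_X-\xi^*K_{\Sigma_1}$ vanishes on them. Hence a general fiber of $\eta$ is \'etale over $\Sigma_1$, thus isomorphic to it. So $(\xi,\eta)$ is an isomorphism, and $\Sigma_2$ is smooth because $X$ is terminal.
\end{proof}

\emph{In the rest of the paper we assume that $\rho_X\geq10$ and $\delta_X\leq3$, and we look for a contradiction.} In particular
\begin{equation}\label{seven}
\dim\N(D,X)\geq7\quad\text{for every prime divisor }D\subset X.\tag{$*$}
\end{equation}

\subsection{Fixed prime divisors}
\begin{proposition}\label{fixed}
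Let $D$ be a fixed prime divisor. Let $\sigma\colon X'\to Y_D$ be an elementary contraction of $D$ on a SQM of $X$, with center $A=\sigma(D)$ and discrepancy $a_D$.
\begin{enumerate}[$(a)$]
\item $\sigma$ is as in Lemma \ref{divisorial}$(a)$ or $(b)$. Thus $D$ is covered by contracted curves of a class $C_D$ with $D\cdot C_D=-1$ and $-K_X\cdot C_D=a_D$, and $Y_D$ is factorial and terminal.
\item Every SQM of $Y_D$ is an isomorphism near $A$, and one of them is Fano. The class $C_D$ depends only on $D$, and $\Mov(X)\cap C_D^\perp=\Mov(Y_D)$ is a facet of $\Mov(X)$.
\item If $a_D=1$, then $D\cap Z_{X'}=\emptyset$, $\dim\N(A,Y_D)\geq6$, and $D\cdot\lambda\geq0$ for every flipping class $\lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
$(a)$ By Lemma \ref{SQM}, $\sigma$ is $K$-negative. Suppose that $\dim A\leq1$ and $a_D\leq1$. Then $\dim\N(D,X')\leq2$, so $D$ meets $Z_{X'}$ by \eqref{seven}, and is not covered by lines. Hence $A$ is a point and $a_D=1$. Then $D\cap Z_{X'}$ consists of finitely many points $x_1,\dots,x_k$, with $k\geq6$ by Lemma \ref{SQM}$(c)$. Set $L=-K_{X'|D}$ and $d=L^3$. On a resolution of $D$ we have $L=-K_X+\sum G_i$, where $G_i\neq0$ is an effective Cartier divisor over $x_i$ and $-G_i$ is relatively semiample. So $G_i^3\geq1$, and $d=(-K_X)^3\cdot D+\sum G_i^3\geq7$.

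By adjunction, vanishing and duality, $(D,L)$ is a del Pezzo variety in the sense of Fujita. So $L$ embeds $D$ in $\pr^{d+1}$ as an intersection of quadrics \cite[\S\S3--6]{Fu}. Suppose that $D$ has a singular point. As $D$ is not a cone, projection from this point is birational onto a $3$-fold of minimal degree $d-2\geq5$, which is swept out by linear $\pr^2$'s. So $D$ is covered by surfaces lying in $\pr^3$'s. These have degree $\leq2$, so $D$ is covered by lines, a contradiction. The only smooth del Pezzo $3$-fold of degree $\geq7$ not covered by lines is $(\pr^3,\ol(2))$ \cite[\S8]{Fu}. There $x_1$ and $x_2$ lie on a curve of degree $2$, against Lemma \ref{cost}.

Finally $Y_D$ is factorial, because $M+(M\cdot C_D)D$ descends for every divisor $M$.

$(b)$ Every SQM $Y$ of $Y_D$ is again the target of an elementary contraction of $D$, so $(a)$ applies to it. The set $Z_Y$ is the union of the center of $D$ and finitely many curves. If the center is a surface, then $D$ is covered by lines and avoids the exceptional curves. By \eqref{seven}, the curves in the center then span a space of dimension $\geq6$. So no surface of $Z_Y$ lies in the exceptional locus of a small elementary contraction.

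By Rem.~\ref{oneside}, every flip between SQM's of $Y_D$ is therefore $K$-negative in one direction, and by Lemma \ref{cost} it does not touch the center. The extraction of $D$ only depends on a neighbourhood of the center, which gives the statements on $C_D$ and $\Mov(Y_D)$. The divisor $-K_{Y_D}$ is movable, so it is nef on some SQM. There no small ray is $K$-trivial, and the other rays are $K$-negative by Lemma \ref{cost}. So this SQM is Fano.

$(c)$ Only the last claim is left. If $D\cdot\lambda<0$, a plane $\Pi$ with $\N(\Pi,X)=\R\lambda$ lies in $D$. It cannot dominate $A$, so it is contracted by $\sigma$ and $\lambda=C_D$. But $\lambda$ is negative on some movable divisor, while $C_D$ is not.
\end{proof}

We say that $D$ is \emph{of type $(3,2)$} if $a_D=1$, that is, if its center is a surface. Two distinct fixed prime divisors $D,E$ are \emph{adjacent} if $D$ is fixed in $Y_E$. This means that one birational rational contraction contracts both, so the relation is symmetric. It holds if $D\cdot C_E=0$, by Prop.~\ref{fixed}$(b)$.

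\begin{lemma}\label{adjacent}
Let $D,E$ be adjacent, and let $\tau\colon Y\to Y_0$ be an elementary contraction of $D$ on a SQM of $Y_E$. The ray of $\tau$ is spanned by the image $\bar C_D$ of $C_D$. We have $D\cdot\bar C_D=-1$, and the discrepancy of $\tau$ is $\bar a_D=a_D+a_E(E\cdot C_D)$. If $E\cdot C_D\neq0$, then $a_E=1$, $a_D=2$ and $\bar a_D=3$.
\end{lemma}
\begin{proof}
The map $X\dasharrow Y_0$ also factors through $Y_D$. So $\bar C_D$ vanishes on $\Nu(Y_0)$, and spans the ray of $\tau$. The integer $D\cdot\bar C_D=-1+(D\cdot C_E)(E\cdot C_D)$ is negative, hence equal to $-1$. This gives the formula for $\bar a_D$, and $\bar a_D\leq3$ by Lemma \ref{divisorial}. If $E\cdot C_D>0$, then $\bar a_D\geq2$ and $\dim\tau(D)\leq1$. As $\rho_{Y_D}-\rho_{Y_0}=1$, the curves in the center of $D$ in $Y_D$ span a space of dimension $\leq2$. So $a_D\geq2$ by Prop.~\ref{fixed}$(c)$.
\end{proof}

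\subsection{Right-angled cones}
Let $W$ be a Mori dream space, or a del Pezzo surface over a field. We say that $\Mov(W)$ is \emph{right-angled} if:
\begin{enumerate}[--]
\item its facets correspond bijectively to the fixed prime divisors $D$, called \emph{walls};
\item the facet of $D$ is given by an integral class $C_D$, with $D\cdot C_D=-1$, which is non-negative on all other prime divisors;
\item $D\cdot C_{D'}=0$ implies $D'\cdot C_D=0$. We then call $D$ and $D'$ \emph{orthogonal}.
\end{enumerate}
We regard $\Mov(W)$ as a polytope of dimension $\rho_W-1$, and dimensions of faces refer to this polytope.

An $n$-dimensional polytope is \emph{simple at edges} if every edge lies in exactly $n-1$ facets. We need two cases of the Nikulin--Khovanskii inequality for such polytopes \cite[Th.~10]{Kh}, see also \cite{PV}. If $n\geq5$, the average number of sides of a $2$-face is less than $5$. If $n\geq9$, the average number of facets of a $3$-face is less than $8$.

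\begin{lemma}\label{right}
Suppose that $\Mov(W)$ is right-angled.
\begin{enumerate}[$(a)$]
\item The walls through a big class are pairwise orthogonal, so the polytope is simple there.
\item A triangular face has at most one big vertex, and a quadrilateral face at most three.
\item Every face of dimension $\geq5$ contains a non-zero class which is not big.
\end{enumerate}
\end{lemma}
\begin{proof}
If $D,D'$ are not orthogonal, then $C_D+C_{D'}$ is non-negative on all prime divisors, hence positive on big classes. This gives $(a)$.

Let $D$ cut a side of a $2$-face, with both ends big. Then $D$ is orthogonal to the walls containing the face, and to the walls of the two neighbouring sides. These conditions determine $\R D$. In a triangle, $\R D$ would contain the opposite vertex, but $\pm D$ is not movable. In a quadrilateral with four big vertices, two opposite walls would be proportional. This proves $(b)$, and $(c)$ follows from the first inequality above.
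\end{proof}

Suppose moreover that $W$ is a factorial terminal Fano $4$-fold. Let $D_1,\dots,D_n$ be walls through a big class, and $a_j=-K_W\cdot C_{D_j}$. They are exceptional for the contraction given by that class. So there is a birational rational contraction $W\dasharrow W_0$ contracting exactly the $D_j$, with $W_0$ $\Q$-factorial and $\Nu(W_0)=\bigcap C_{D_j}^\perp$. By orthogonality $W_0$ is factorial, hence terminal, and $-K_{W_0}=-K_W+\sum a_jD_j$.

\begin{lemma}\label{edge}
In this situation, suppose that $D_1,\dots,D_n$ cut out an edge whose two ends define rational contractions onto $\pr^1$. If all $a_j\geq2$, then $-K_{W_0}$ is primitive in $\Pic(W)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{divisorial} to the extraction of a single $D_j$ over any SQM $W_0'$ of $W_0$. It shows that the center of $D_j$ has dimension $\leq1$, so $\dim Z_{W_0'}\leq1$. The two ends $u,u'$ are not both nef on $W_0$: otherwise $(u+u')^4=0$, while $u+u'$ is big. So $W_0$ has a flip. By Rem.~\ref{oneside} and Lemma \ref{cost} it is $K$-negative in one direction. Hence some $W_0'$ contains a line.
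\end{proof}

\section{Fano $4$-folds to $3$-folds}\label{3folds}
\noindent In this section we show the following, under our standing assumptions.
\begin{thm}\label{no3}
$X$ has no rational contraction onto a $3$-fold.
\end{thm}
\begin{proof}
Otherwise there is a $K$-negative special contraction $f\colon X'\to T$, with $X'$ a SQM of $X$ and $\dim T=3$. Let $\ff$ be the class of a general fiber; it has degree $2$. What we prove about $T$ holds for all such targets, and in particular for all SQM's of $T$.

\begin{parg}\label{setup}
By (F1) and Lemma \ref{base}, $T$ is factorial and canonical with isolated singularities. Let $m=\rho_X-\rho_T-1$. By \cite[Lemmas 3.4 and 3.5]{C20}, exactly $m$ prime divisors $B_i\subset T$ have reducible preimage, and they are pairwise disjoint. Moreover $f^*B_i=E_i+\hat E_i$, and the general fiber over $B_i$ is a pair of lines. So $E_i,\hat E_i$ avoid $Z_{X'}$, and they are of type $(3,2)$ by (F2).

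If $m\geq2$, then $\N(E_1,X)$ is orthogonal to the independent classes $E_2,\dots,E_m,\hat E_2$. So $m\leq3$ and $\rho_T\geq6$. By \eqref{seven}, $\dim\N(B_i,T)\geq7-(m+1)\geq3$.
\end{parg}

\begin{step}\label{flops}
Every small ray $R$ of $T$ is $K$-trivial, and $B_i\cdot R=0$. Some exceptional curve $\ell\subset X'$ maps birationally onto a curve with class in $R$.
\end{step}
\begin{proof}
A Gorenstein canonical $3$-fold with isolated singularities has no $K$-negative small contraction \cite[Th.~2.2]{DN}. Applying this to $T$ and to the flip of $R$, we get $K_T\cdot R=0$.

Take an extremal ray of $X'$ over the contraction of $R$, not contracted by $f$. Its locus has dimension $\leq2$, and its fibers have dimension $1$. By Lemma \ref{flip} it is not $K$-negative, so it contains an exceptional curve $\ell$. A general fiber over $f(\ell)$ meets $\ell$ only once, by Lemma \ref{cost}. Finally $\ell$ is disjoint from $f^*B_i$.
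\end{proof}

\begin{step}\label{points}
Every elementary divisorial contraction $g\colon T\to T_0$ is the blow-up of a smooth point.
\end{step}
\begin{proof}
Let $G=\Exc(g)$. As $\dim\N(G,T)\leq2$, $G$ is none of the $B_i$, so $D=f^*G$ is a fixed prime divisor. A MMP for $D$ over $T_0$ contracts it. We get $X''\to Y_D\to T_0$, with $X''$ a SQM of $X$. By Prop.~\ref{fixed}$(b)$ and Lemma \ref{SQM}$(d)$ we can take $h\colon Y_D\to T_0$ $K$-negative. Its fibers have dimension $\leq2$. Since $G\cdot f_*C_D=-1$, $T_0$ is factorial, hence canonical. We have $a_D\geq2$, for otherwise $\dim\N(D,X)\leq1+\rho_X-\rho_{T_0}\leq6$.

Suppose that $g(G)$ is a curve. Then the center $A$ of $D$ is a curve, and a general fiber of $D\to A$ is $\pr^2$. By Rem.~\ref{generic} this $\pr^2$ also lies in $X'$, and $f$ maps it onto a curve, which is impossible. So $g(G)$ is a point $t$.

We claim that $\dim h^{-1}(t)=1$. Let $\Xi\subset h^{-1}(t)$ be an irreducible surface. As $\dim Z_{Y_D}\leq1$, it has a transform $\Pi\subset X$, and $\Pi\not\subset D$. The fiber of $X'$ over $t$ is $D$, so $\Pi$ is one of the planes of $X\dasharrow X'$. Let $\lambda$ be its flipping class. The map $X\dasharrow T_0$ is defined at the general point of $\Pi$, so the pull-back of an ample divisor of $T_0$ is non-negative on $\lambda$. Hence it vanishes on a corresponding exceptional curve $\ell\subset X'$. Now $f$ does not contract $\ell$, so $D\cdot\ell=G\cdot f_*\ell<0$ and $D\cdot\lambda>0$. Thus every curve in $\Pi$ meets $D$, and every curve in $\Xi$ meets $Z_{Y_D}$.

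So $\Xi$ is not covered by lines, and by Lemma \ref{surfaces} it is a Veronese. If it meets $A$, its conics through a point of $A$ give infinitely many curves of degree $\leq0$ in $X''$. If it does not, $\Xi\cap Z_{Y_D}$ is finite, and a general conic avoids it. Both are impossible, which proves the claim.

The fiber $h^{-1}(t)$ meets the smooth locus of $Y_D$. If $A$ is a curve, this is Lemma \ref{divisorial}$(b)$. If $A$ is a point, a component through $A$ has degree $\leq2$, so its transform in $X''$ is an exceptional curve, and Lemma \ref{flip}$(a)$ applies. By Lemma \ref{base}, $T_0$ is smooth at $t$. So $G$ has discrepancy $\geq2$, and the computation for $d=2$ in Lemma \ref{divisorial} gives $(G,-G_{|G})=(\pr^2,\ol(1))$.
\end{proof}

\begin{parg}\label{pencil}
It follows that $-K_T$ is nef and big, and that only finitely many curves of $T$ have degree $0$. A special contraction $T\to\Sigma$ onto a surface is elementary, by (F2) and \ref{points}. The preimage of a negative curve $B$ is contracted over the contraction of $B$, so $\Sigma$ is a smooth del Pezzo surface by Lemma \ref{dP}. In particular $\Sigma$ maps onto $\pr^1$.

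In any case, some SQM of $T$ maps onto $\pr^1$. Otherwise all non-zero movable classes are big. The form $-K_T\cdot M\cdot M'$ is invariant under flops, and $-K_T\cdot G\cdot M=2M\cdot C_G$, where $C_G$ is the class of $\pr^1\subset\pr^2=G$. So $\Mov(T)$ is right-angled, against Lemma \ref{right}$(c)$.

Let $T\to\pr^1$ be any contraction. Its general fiber $F$ is a smooth del Pezzo surface. By \ref{points} the generic fiber has no birational contraction, so it has Picard number $d\leq2$, and $F\not\cong\mathbb{F}_1$. If $d=2$, then $T$ has a rational contraction onto a surface. Since $\rho_T\geq6$, there are reducible fibers. Each of their components $G$ is fixed, so $K_T^2\cdot G=4$. As $K_F^2\leq9$, we get $F\cong\pr^1\times\pr^1$, and there are $\rho_T-1-d$ reducible fibers, with two components each.

Finally $m\leq1$. Indeed $B_1$ and $B_2$ would be disjoint, and nef by \ref{flops} and \ref{points}. By the Hodge index theorem they would be supports of fibers of a contraction onto $\pr^1$. Then $\N(B_1,T)$ would be orthogonal to all vertical divisors, so of dimension $\leq2$, against \ref{setup}. Therefore $\rho_T\geq8$.
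\end{parg}

\begin{step}\label{P3}
Up to flops, $T$ is the blow-up of $\pr^3$ at $7$ points, no four of them coplanar. Moreover $m=1$, and some SQM of $T$ is a $\pr^1$-bundle over a surface $\Sigma$.
\end{step}
\begin{proof}
Suppose that $T$ has no rational contraction onto a surface. Then $d=1$, and $T\to\pr^1$ has at least $6$ reducible fibers. After flops inside these fibers, we can blow down one component of each. The resulting $T_1\to\pr^1$ has $-K_{T_1}$ nef and $(-K_{T_1})^3>6\cdot8$, so $(-K_{T_1/\pr^1})^3=(-K_{T_1})^3-48>0$. But for a normal family over a curve, with relatively ample anticanonical divisor and K-semistable general fiber, the top power of the relative anticanonical divisor is $\leq0$ \cite{CP}. Applying this to the relative anticanonical model of $T_1$, we get a contradiction.

So, up to flops, there is an elementary contraction $T\to\Sigma$ as in \ref{pencil}. Compose it with a conic bundle $\Sigma\to\pr^1$. The general fiber is $\pr^1\times\pr^1$, with both rulings invariant under monodromy. By Tsen's theorem some divisor $\xi$ has degree $1$ on the fibers of $T\to\Sigma$. This flat morphism is therefore a $\pr^1$-bundle. Write $-K_T=2\xi+A$ with $A\in\Pic(\Sigma)$. If $G$ is the preimage of a $(-1)$-curve $B$, then $C_G$ has degree $2$ and maps to $[B]$, so $A\cdot B$ is even. Hence $K_T$ is divisible by $2$.

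Choose $\Sigma\to\pr^2$ contracting $k=\rho_T-2\geq6$ curves, and blow down their preimages after flops. We get an elementary contraction $T_1\to\pr^2$, again a $\pr^1$-bundle $\pr(\mathcal V)$. As $K_{T_1}$ is even, we can assume that $c_1(\mathcal V)=-1$. Then
$$56-8c_2(\mathcal V)=(-K_{T_1})^3=(-K_T)^3+8k>48.$$
So $c_2(\mathcal V)\leq0$ and $\chi(\mathcal V)=1-c_2(\mathcal V)>0$. Since $h^2(\mathcal V)=h^0(\mathcal V(-2))$, $\mathcal V$ has a section. On the other hand $H^0(\mathcal V(-1))=0$, for otherwise the minimal sections over general lines of $\pr^2$ would have degree $\leq0$. So the section vanishes on a finite scheme of length $c_2(\mathcal V)$, that is nowhere. Thus $\mathcal V=\ol\oplus\ol(-1)$, and $T_1$ is the blow-up of $\pr^3$ at a point.

Recall that $T$ has no curve of negative degree, and finitely many of degree $0$. So the $k$ points are not on the exceptional divisor of $T_1$, and no four of the $k+1$ points of $\pr^3$ are coplanar. Finally $(-K_T)^3>0$ gives $k=6$. So $\rho_T=8$ and $m=1$.
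\end{proof}

We drop the index from $B_1,E_1,\hat E_1$. Let $G_i\subset T$ be the exceptional divisors over $\pr^3$, $e_i=C_{G_i}$, and $l$ the class of a general line of $\pr^3$. Let $\Gamma_{ij}\equiv l-e_i-e_j$ be the transform of the line through two of the points. It spans a small ray and is the only curve in it, since it is the base locus of a pencil which is negative on it. A prime divisor which is trivial on all $\Gamma_{ij}$ is a positive multiple of $-\frac12K_T$. This applies to $B$. So by Prop.~\ref{fixed}$(c)$, the divisor $N=f^*(-\frac12K_T)$ is non-negative on all flipping classes.

\begin{step}\label{noM}
No divisor $M$ on $X$ with $M\cdot\ff=1$ is non-negative on all flipping classes.
\end{step}
\begin{proof}
The map $f_*\colon E^\perp\cap K_X^\perp\to\N(T)$ is an isomorphism, so such an $M$ induces a linear form $\beta$ on $\N(T)$. Apply \ref{flops} to $\Gamma=\Gamma_{ij}$ and to its flop. As $[\Gamma]$ is primitive, Lemma \ref{SQM}$(b)$ gives flipping classes $\lambda_\pm$ with $f_*\lambda_\pm=\pm\Gamma$ and $E\cdot\lambda_\pm=0$. Their sum lies in $\ker f_*\cap E^\perp=\R\ff$ and has degree $2$, so it is $\ff$. Hence $M\cdot\lambda_+\in\{0,1\}$, and $\beta(\Gamma)=M\cdot(\lambda_+-\frac12\ff)=\pm\frac12$. The same holds for the classes $3l-\sum_{i\neq k}e_i$, because a standard Cremona map is a SQM of $T$ which turns such a class into some $\Gamma_{ij}$.

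Set $t_i=\beta(\frac12l-e_i)$. Any two, and any six, of these seven numbers have sum $\pm\frac12$. So $t_2,\dots,t_7$ take at most two values, and two of them are equal, say to $\frac14$ up to sign. Then every $t_i$ is $\frac14$ or $-\frac34$, and at most one is $-\frac34$. So six of them have sum $\frac32$, a contradiction.
\end{proof}

\begin{parg}
We conclude by contradicting \ref{noM}. Let $D=f^*G_1$. We have $(E+\hat E)\cdot C_D=B\cdot e_1>0$, so we can assume that $E\cdot C_D>0$. Let $Y=Y_E$, taken with an elementary contraction $Y\to T$. The divisor $D$ is fixed in $Y$. By Lemma \ref{adjacent}, a SQM of $Y$ is the blow-up of a smooth point $y\in Y_0$, with exceptional divisor $D$. We can take $Y_0$ with an elementary contraction $Y_0\to T_0$, where $T\to T_0$ contracts $G_1$.

We claim that $Y\to T$ is smooth over the general point of every prime divisor $\Delta\subset T$. Otherwise $\Delta\neq B$, and the general fiber over $\Delta$ consists of lines. Then $f^{-1}(\Delta)$ is covered by lines and avoids $Z_{X'}$, so $\Delta\cdot\Gamma_{ij}=0$ by \ref{flops}. Hence $\Delta$ meets $G_1$. The preimage of $\Delta$ in $Y_0$ then contains $y$, and it is covered by lines. Take a line through $y$, of multiplicity $\mu$ at $y$. Its transform $\ell$ has $K\cdot\ell=3\mu-1$ and $D\cdot\ell=\mu$. By Lemma \ref{SQM}$(b)$, applied to the Fano model of $Y$, $3\mu-1$ divides $\mu$. This is absurd.

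Now choose models with $Y\to T\to\Sigma$ regular. By the claim, the general fiber $F$ of $Y\to\Sigma$ is a $\pr^1$-bundle over $\pr^1$. It is del Pezzo by Rem.~\ref{generic}.

If $F\cong\mathbb{F}_1$, the $(-1)$-curves sweep out a fixed prime divisor $\Theta\subset Y$ with $\bar a_\Theta=1$ and $\Theta\cdot\ff=1$. By Lemma \ref{adjacent}, $\Theta$ is of type $(3,2)$ in $X$. By Prop.~\ref{fixed}$(c)$, this contradicts \ref{noM}.

If $F\cong\pr^1\times\pr^1$, the second ruling gives another rational contraction of $X$ onto a $3$-fold, which we can take special. Its general fiber $\ff'$ maps isomorphically onto a fiber of $T\to\Sigma$, so $N\cdot\ff'=1$. This contradicts \ref{noM} for the second contraction.\qedhere
\end{parg}
\end{proof}

\section{Fano $4$-folds with no rational contraction onto a $3$-fold}\label{no3folds}
\noindent In this section we complete the proof of Th.~\ref{main}. We first attach a quadratic form to every divisor of type $(3,2)$. Then we show that such a divisor exists, and study its facet.

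\subsection{The intersection form on the center}
Let $E$ be of type $(3,2)$, let $Y$ be the Fano model of $Y_E$, and $S\subset Y$ the center of $E$. For $M,M'\in\Nu(Y)$ set
$$q(M,M')=M\cdot M'\cdot S,\qquad q(M)=q(M,M),\qquad w=-K_Y.$$
By Prop.~\ref{fixed}$(b)$, $q$ can be computed on any SQM of $Y$, and movable divisors of $Y$ are nef on $S$. By the Hodge index theorem $q$ has exactly one positive eigenvalue, and its radical is $\N(S,Y)^\perp$. So $q$ has rank $\geq6$.

\begin{lemma}\label{key}
For every fixed prime divisor $D\subset Y$ there is an integer $m_D\geq0$ such that $q(D,M)=m_D\,M\cdot\bar C_D$ for all $M$.
\end{lemma}
\begin{proof}
By Lemma \ref{adjacent} we have $D\cdot C_E=0$, so $S\not\subset D$. Let $\tau\colon Y'\to Y_0$ contract $D$ on a SQM of $Y$. We must show that $\tau$ contracts every curve $\Gamma\subset S\cap D$. Suppose not, so that $\dim\tau(D)>0$.

If $\bar a_D=1$, a contracted line passes through every point of $\Gamma$. By Lemma \ref{cost} these lines lie in $Z_{Y'}$, the union of $S$ and finitely many curves. This gives $S\subset D$, a contradiction.

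If $\bar a_D=2$, then $E\cdot C_D=0$, and the general fiber $\pr^2$ of $D\to\tau(D)$ meets $S$. So the curves of class $\bar C_D$ which meet $S$ cover $D$. After extracting $E$ they have class $C_D-kC_E$ with $k>0$. As they cover a divisor, this class is non-negative on $\Mov(X)$. But $C_D$ spans an extremal ray of $\Mov(X)^\vee$, again a contradiction.
\end{proof}

\begin{lemma}\label{rank2}
Let $V$ be the generic fiber of a rational contraction $X\dasharrow\pr^1$. Then $\rho_V\leq2$. If $\rho_V=2$, then $X$ has a divisor of type $(3,2)$.
\end{lemma}
\begin{proof}
By Rem.~\ref{generic} and Th.~\ref{no3}, $V$ has no small contraction and no contraction onto a surface. Hence it has at most one contraction onto a curve. Let $\rho_V\geq2$. If $V$ has a contraction onto a curve, choose an extremal ray not contracted by it. If not, all rays are divisorial. In that case choose a ray whose divisor is not contracted to a point; it exists, because a ray which is positive on a divisor contracted to a point has fibers of dimension $1$.

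In both cases we get $V\to V'$ contracting a divisor onto a curve $\gamma$, and $V'$ has no non-constant contraction of fiber type. This contraction is induced by a divisor $E$ of type $(3,2)$, and $V'$ is the generic fiber of $Y_E\dasharrow\pr^1$. Let $u\in\Nu(Y_E)$ be the class of a fiber.

If $\rho_{V'}\geq2$, the extremal rays of $\Eff(V')$ are not nef. So they are spanned by exceptional divisors of elementary contractions. The closure $D\subset Y_E$ of such a divisor is fixed, with $u\cdot\bar C_D=0$. Then $D\cdot\gamma=q(D,u)=0$ by Lemma \ref{key}. So $\gamma\equiv0$, which is absurd.
\end{proof}

\subsection{Existence of a divisor of type $(3,2)$}
\begin{proposition}\label{exists}
$X$ has a fixed prime divisor of type $(3,2)$.
\end{proposition}
\begin{proof}
Suppose not. We first exclude a $K$-negative special contraction $X'\to\Sigma$ of a SQM onto a surface. Suppose that a curve $B$ has reducible preimage. By (F2) and Rem.~\ref{generic}, each component $D$ meets the general fiber over $B$ in copies of $\pr^2$, whose curves have class in $\R C_D$. Two of these, for different $D$, meet along a curve, which is impossible. The generic fiber has no birational contraction and no conic bundle, so it has Picard number $1$. Hence $X'\to\Sigma$ is elementary, and $\Sigma$ is a del Pezzo surface by Lemma \ref{dP}. Composing with a conic bundle $\Sigma\to\pr^1$ contradicts Lemma \ref{rank2}.

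So every non-zero movable class which is not big defines a map onto $\pr^1$. Such classes are therefore vertices of $\Mov(X)$, which we call \emph{cusps}. By Lemma \ref{adjacent}, adjacent divisors are orthogonal. Hence $\Mov(X)$ is right-angled and simple at edges.

At a cusp with fiber class $u$ we have $\rho_V=1$, so the walls through $u$ are the components of the reducible fibers. By (F2) two of them are orthogonal, unless they form a whole fiber. Since $u\cdot C_D=0$, each reducible fiber is $D+D'$, with $D\cdot C_{D'}=D'\cdot C_D=1$. The classes $C_D+C_{D'}$ vanish on all vertical divisors, so they are proportional. Thus the vertex figure at $u$ is a cube.

We claim that no $2$-face is a triangle. By Lemma \ref{right}$(b)$ a triangle has two cusps. So its sides are cut by walls $D_1,D_2,D_3$, with $u=D_1+D_2$ and $u'=D_1+D_3$ fibers. Write $C_i=C_{D_i}$ and $a_i=a_{D_i}\in\{2,3\}$. Then $u'\cdot C_2=u\cdot C_3=x$, where $x=1$ if the third vertex is big, and $x=2$ if it is a cusp. Contract the walls through the edge $uu'$, and write $-K_{W_0}=\alpha u+\beta u'$. Intersecting with $C_1+C_2$ and $C_1+C_3$ gives
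$$\beta x=a_1+a_2,\qquad \alpha x=a_1+a_3.$$
By (F3) for the general fibers, $\alpha$ and $\beta$ have numerator $\leq4$. So $\alpha=\beta=4$ if $x=1$, and $\alpha=\beta=a_1$ if $x=2$. Both contradict Lemma \ref{edge}.

Now consider a $3$-face with $c$ cusps and $p$ facets, of which $p_k$ are $k$-gons. Big vertices have valence $3$ and cusps have valence $4$, so Euler's formula gives
$$p=6+c+\tfrac12\textstyle\sum_{k\geq4}(k-4)p_k.$$
If $c\geq2$, then $p\geq8$. If $c\leq1$, then $p_4\leq4c$ by Lemma \ref{right}$(b)$, which gives $p\geq12-2c$. So every $3$-face has at least $8$ facets. As $\rho_X-1\geq9$, this contradicts the Nikulin--Khovanskii inequality.
\end{proof}

\subsection{The facet of a divisor of type $(3,2)$}
Let again $E$ be any divisor of type $(3,2)$, with $Y,S,q,w$ as above.

\begin{lemma}\label{hyperbolic}
The form $q$ is non-degenerate, and $\Mov(Y)$ is right-angled.
\end{lemma}
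\begin{proof}
First, $Y$ has no elementary rational contraction of fiber type. Its target would be a surface $\Sigma$, and del Pezzo by Lemmas \ref{dP} and \ref{adjacent}. Compose with a conic bundle $\Sigma\to\pr^1$. As $\dim\N(S,Y)\geq6$, $S$ dominates $\pr^1$. So the generic fiber of $X\dasharrow\pr^1$ has Picard number $\geq3$, against Lemma \ref{rank2}. Hence $\Mov(Y)$ is defined by the inequalities $M\cdot\bar C_D\geq0$.

Suppose that the radical $\mathcal R$ of $q$ is not zero. We show that it contains a non-zero movable class. Otherwise the fixed prime divisors in $\mathcal R$ are linearly independent, so there are at most $\dim\mathcal R$ of them. For every other fixed prime divisor we have $m_D>0$, so $\bar C_D$ vanishes on $\mathcal R$. Then $\Mov(Y)\cap\mathcal R$ is defined in $\mathcal R$ by at most $\dim\mathcal R$ inequalities, and cannot be zero.

The form $q(\cdot,w)$ is non-negative on $\Eff(Y)$, and vanishes exactly on $\Eff(Y)\cap\mathcal R$. So a non-zero movable class in $\mathcal R$ defines a rational contraction of fiber type, all of whose vertical prime divisors lie in $\mathcal R$. The generic fiber then has Picard number at least the rank of $q$, so at least $6$. By Lemma \ref{rank2} the target is a surface. The generic fiber is thus a del Pezzo surface with no conic bundle, by Th.~\ref{no3}. Its nef cone is right-angled, with $C_D=D/|D^2|$ for $D$ an orbit of disjoint $(-1)$-curves. This contradicts Lemma \ref{right}$(c)$.

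So $\mathcal R=0$ and all $m_D>0$. Finally $m_D\,D'\cdot\bar C_D=q(D,D')=m_{D'}\,D\cdot\bar C_{D'}$.
\end{proof}

\begin{proposition}\label{facet}
Every wall $D$ of $\Mov(Y)$ has $\bar a_D=1$. The number $m=m_D$ does not depend on $D$, and $q(w)\leq m$.
\end{proposition}
\begin{proof}
Set $n=\rho_Y-2\geq7$.
\begin{parg}
Let $u\in\Pic(Y)$ be a primitive movable class which is not big; we call it a \emph{cusp}. A covering family of curves of $u$-degree $0$ has class $\sum c_D\bar C_D$, with $c_D\geq0$ and $D$ ranging over the walls through $u$. The effective class $M=\sum c_DD/m_D$ has $q(M)\geq0$ and $q(M,u)=0$. So $q(u)=0$. As $q$ has signature $(1,n+1)$, cusps are vertices. They define special rational contractions onto $\pr^1$, or onto a surface of Picard number $1$.

The form $q$ is negative definite on the $n$-dimensional space $u^\perp/\R u$. The walls through $u$ span this space. They satisfy a linear relation with all coefficients positive, because $q(u,\cdot)$ vanishes on $\Mov(Y)$ only at $u$. For two of them, the integer $(D\cdot\bar C_{D'})(D'\cdot\bar C_D)=q(D,D')^2/(m_Dm_{D'})$ is $0$ or $1$, so their images are orthogonal or opposite. Hence these walls form $n$ mutually orthogonal pairs $D_j,D_j'$, with
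$$D_j\cdot\bar C_{D_j'}=D_j'\cdot\bar C_{D_j}=1,\qquad m_{D_j}=m_{D_j'}=:m_j,\qquad D_j+D_j'=b_ju,$$
for some integers $b_j\geq1$. The vertex figure is a cube. Let $a_j\geq a_j'$ be the values of $\bar a$ on $D_j,D_j'$. The class $f_j=\bar C_{D_j}+\bar C_{D_j'}$ has degree $s_j=a_j+a_j'$.
\end{parg}

\begin{step}\label{types}
If $u$ defines a map onto $\pr^1$, then all $a_j'\geq2$. If it defines a map onto a surface, then the pairs $(a_j,a_j')$ are either all $(2,1)$ or all $(1,1)$.
\end{step}
\begin{proof}
In the first case, a wall $D$ through $u$ with $\bar a_D=1$ is of type $(3,2)$ in $X$. Its center lies in a fiber of $Y_D\dasharrow\pr^1$. This contradicts Lemma \ref{hyperbolic} for $D$.

In the second case $D_j+D_j'$ is the pull-back of an irreducible curve. The centers dominate this curve, so $a_j\leq2$. Work on the preimage of a general transversal arc. It is a $3$-fold with general fiber $F$ and special fiber $\Phi+\Phi'$, cut by $D_j$ and $D_j'$. By Rem.~\ref{generic} both contractions are regular on it. Set $L=-K$ and $c=\Phi\cdot\Phi'$. From $(L+a_j\Phi)^2\cdot\Phi=0$ we get $L^2\cdot\Phi=2a_jL\cdot c-a_j^2\Phi^3$. The same holds for $\Phi'$, and $\Phi^3+\Phi'^3=0$.

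If $a_j=a_j'=1$, then $K_F^2=4L\cdot c$ is divisible by $4$. If $a_j=2$, then $\Phi$ consists of $k$ copies of $\pr^2$, with $c\equiv k\bar C_{D_j}$ and $\Phi^3=k$. As $\bar C_{D_j}$ and $\bar C_{D_j'}$ are not proportional, $a_j'=1$. Then $K_F^2=4k+5k$, so $K_F^2=9$. Hence the two types do not occur together.
\end{proof}

\begin{parg}
The walls $D_1,\dots,D_n$ cut out an edge starting at $u$. Let $Y\dasharrow W_0$ contract them, and set
$$w_0=-K_{W_0}=w+\textstyle\sum a_jD_j,\qquad \nu=q(w,u)=q(w_0,u),\qquad\theta=q(w_0)/\nu.$$
We have $s_jm_j=q(w,D_j+D_j')=b_j\nu$ and $q(w_0)=q(w)+\sum a_j^2m_j$. Hence
\begin{equation}\label{ineq}
0<\frac{q(w)}{\nu}=\theta-\sum_{j=1}^n\frac{b_ja_j^2}{s_j}.\tag{$**$}
\end{equation}
We compute $\theta$ from the other end of the edge.

\emph{Case 1: the other end is big.} It lies on one more wall $G$, orthogonal to all $D_j$. Write $w_0=\alpha u+\beta G$, and let $e=u\cdot\bar C_G\geq1$. Then $\alpha e-\beta=\bar a_G$, $\nu=\beta m_Ge$, and $q(w_0)=\alpha\nu+\beta\bar a_Gm_G$. So $\theta=(2\bar a_G+\beta)/e$. Moreover $\beta\,(G\cdot f_j)=s_j$.

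\emph{Case 2: the other end is a cusp $u^*$.} Write $w_0=\alpha u+\beta u^*$. Then $\theta=2\alpha$. Each $D_j$ belongs to one of the pairs of $u^*$. With $f_j^*$ and $s_j^*$ defined by that pair, $\alpha\,(u\cdot f_j^*)=s_j^*$.

By (F3), in both cases the numerator of $\beta$ is at most $4$, and at most $3$ if $u$ defines a map onto a surface. In Case 2 the same holds for $\alpha$ and $u^*$.
\end{parg}

\begin{parg}
Suppose that all pairs are $(2,1)$. Then \eqref{ineq} gives $\theta>28/3$. But $\theta\leq9$ in Case 1, and $\theta\leq8$ in Case 2.

Suppose that $u$ defines a map onto $\pr^1$. Then $a_j^2/s_j\geq1$, so $\theta>7$.

In Case 1 this forces $e=1$, so $\theta=\alpha+\bar a_G$ and $\alpha>4$. Contracting $G$ too, we get a factorial terminal Fano $4$-fold with Picard number $1$ and anticanonical class $w_0+\bar a_GG=\alpha(u+G)$. By (F3) it is $\pr^4$, and $\alpha=5$. Then $\bar a_G=3$, so $G$ is the exceptional divisor of the blow-up of a point. Thus $u$ is the class of the hyperplanes through this point, and does not define a map onto $\pr^1$.

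In Case 2 we get $\alpha>7/2$. So $\alpha=4$, and $u^*$ defines a map onto $\pr^1$. Now $4$ divides $s_j^*\leq6$, so all pairs of $u^*$ are $(2,2)$, by \ref{types}. We can therefore exchange $u$ and $u^*$, and get $\beta=4$. This contradicts Lemma \ref{edge}.
\end{parg}

\begin{parg}
So all pairs at all cusps are $(1,1)$. By Lemma \ref{right}$(c)$ every facet contains a cusp, hence $\bar a_D=1$ for every wall $D$. Now $\beta\leq2$ in Case 1 and $\alpha\leq2$ in Case 2, so $\theta\leq4$. Then \eqref{ineq} gives $\sum b_j<8$. Thus $n=7$, $b_j=1$, $m_j=\nu/2$ and $q(w)\leq\nu/2$.

In particular, the walls through one cusp have the same $m_D$. Two facets meeting in a face of codimension $2$ share a cusp, by Lemma \ref{right}$(c)$. Any two facets of a polytope are joined by a chain of such pairs, so $m_D$ is constant.\qedhere
\end{parg}
\end{proof}

\begin{proof}[Proof of Th.~\ref{main}]
By Prop.~\ref{product} it is enough to exclude $\delta_X\leq3$. In that case $X$ has a divisor $E$ of type $(3,2)$, by Prop.~\ref{exists}. By Lemma \ref{hyperbolic}, the facets of $\Mov(X)$ meeting $\Mov(Y_E)$ in codimension $2$ are the $\Mov(Y_D)$ with $D$ adjacent to $E$. These $D$ are again of type $(3,2)$, by Prop.~\ref{facet} and Lemma \ref{adjacent}. Hence every facet of $\Mov(X)$ belongs to a divisor of type $(3,2)$.

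For each such $E$ we have $\Nu(X)=\R E\oplus\Nu(Y_E)$. With $q,w,m$ attached to $E$, define $\kappa_E\in\N(X)$ by
$$E\cdot\kappa_E=1,\qquad M\cdot\kappa_E=q(M,w)/m\quad\text{for }M\in\Nu(Y_E).$$
Then $\kappa_E$ is positive on $\Mov(Y_E)\smallsetminus\{0\}$. Since $-K_X=w-E$, Prop.~\ref{facet} gives $-K_X\cdot\kappa_E\leq0$. If $D$ is adjacent to $E$, then $D\in\Nu(Y_E)$ and $D\cdot\kappa_E=\bar a_D=1$.

Let $E'$ be adjacent to $E$. Consider the walls $D$ of $\Mov(Y_E)$ which cut the facets of its facet $\Mov(Y_E)\cap\Mov(Y_{E'})$. The classes $\bar C_D$ and $\bar C_{E'}$ span $\N(Y_E)$. Since $q$ is non-degenerate, the $D$'s and $E'$ span $\Nu(Y_E)$. Each $D$ shares a big class with $E'$, so it is adjacent to $E'$ too. Thus $\kappa_E$ and $\kappa_{E'}$ both take the value $1$ on a set of generators of $\Nu(X)$, and they are equal.

So $\kappa=\kappa_E$ does not depend on $E$. It is positive on the non-zero classes of every facet of $\Mov(X)$, hence on $\Mov(X)\smallsetminus\{0\}$. But $-K_X$ is ample and $-K_X\cdot\kappa\leq0$, a contradiction.
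\end{proof}

\begin{thebibliography}{BCHM}
\bibitem[AW]{AW} M.~Andreatta and J.A.~Wi\'sniewski, \emph{A note on nonvanishing and applications}, Duke Math. J. \textbf{72} (1993).
\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.D.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).
\bibitem[C13]{C13} C.~Casagrande, \emph{On the birational geometry of Fano 4-folds}, Math. Ann. \textbf{355} (2013).
\bibitem[C17]{C17} C.~Casagrande, \emph{Fano 4-folds, flips, and blow-ups of points}, J. Algebra \textbf{483} (2017).
\bibitem[C20]{C20} C.~Casagrande, \emph{Fano 4-folds with rational fibrations}, Algebra Number Theory \textbf{14} (2020); arXiv:1902.01835.
\bibitem[C22]{C22} C.~Casagrande, \emph{Fano 4-folds with a small contraction}, Adv. Math. \textbf{405} (2022).
\bibitem[C24]{C24} C.~Casagrande, \emph{Fano 4-folds with $b_2>12$ are products of surfaces}, Invent. Math. \textbf{236} (2024).
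\bibitem[C25]{C25} C.~Casagrande, \emph{Towards the classification of Fano 4-folds with $b_2\geq7$}, arXiv:2508.21207.
\bibitem[CCF]{CCF} C.~Casagrande, G.~Codogni, and A.~Fanelli, \emph{The blow-up of $\pr^4$ at 8 points and its Fano model, via vector bundles on a del Pezzo surface}, Rev. Mat. Complut. \textbf{32} (2019).
\bibitem[CS]{CS} C.~Casagrande and S.A.~Secci, \emph{Classifying Fano 4-folds with a rational fibration onto a 3-fold}, arXiv:2408.10337.
\bibitem[CP]{CP} G.~Codogni and Zs.~Patakfalvi, \emph{Positivity of the CM line bundle for families of K-stable klt Fano varieties}, Invent. Math. \textbf{223} (2021).
\bibitem[DN]{DN} G.~Della Noce, \emph{On the Picard number of singular Fano varieties}, Int. Math. Res. Not. (2014); arXiv:1202.1154.
\bibitem[Fu]{Fu} T.~Fujita, \emph{Classification theories of polarized varieties}, Cambridge University Press, 1990.
\bibitem[GHS]{GHS} T.~Graber, J.~Harris, and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003).
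\bibitem[HK]{HK} Y.~Hu and S.~Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. \textbf{48} (2000).
\bibitem[Ka93]{Ka93} Y.~Kawamata, \emph{The minimal discrepancy of a 3-fold terminal singularity}, appendix to V.V.~Shokurov, \emph{3-fold log flips}, Russian Acad. Sci. Izv. Math. \textbf{40} (1993).
\bibitem[Ka00]{Ka00} Y.~Kawamata, \emph{On effective non-vanishing and base-point-freeness}, Asian J. Math. \textbf{4} (2000).
\bibitem[Kh]{Kh} A.G.~Khovanskii, \emph{Hyperplane sections of polyhedra, toroidal manifolds, and discrete groups in Lobachevskii space}, Funct. Anal. Appl. \textbf{20} (1986).
\bibitem[Ko86]{Ko86} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. \textbf{123} (1986).
\bibitem[Ko96]{Ko96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
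\bibitem[Ma]{Ma} D.~Markushevich, \emph{Minimal discrepancy for a terminal cDV singularity is 1}, J. Math. Sci. Univ. Tokyo \textbf{3} (1996).
\bibitem[Ni]{Ni94} V.V.~Nikulin, \emph{On the Picard number of Fano 3-folds with terminal singularities}, J. Math. Kyoto Univ. \textbf{34} (1994).
\bibitem[PV]{PV} L.~Potyagailo and E.~Vinberg, \emph{On right-angled reflection groups in hyperbolic spaces}, Comment. Math. Helv. \textbf{80} (2005).
\bibitem[Se]{Se} S.A.~Secci, \emph{The blow-up of the cubic fourfold along eight planes is Fano}, arXiv:2610.25532.
\bibitem[Ta]{Ta} H.~Takagi, \emph{The existence of Gorenstein terminal fourfold flips}, arXiv:math/9905067.
\end{thebibliography}
\end{document}
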